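\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\et}{\text{\rm \'et}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\cl}{cl}
\numberwithin{equation}{section}

\title[Supersingular representations and large Galois representations]{Supersingular representations of $\GL_2(F)$ and modulo $p$ Galois representations of large dimension}
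\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $p$ be odd and let $F\neq\Q_p$ be a finite extension of $\Q_p$.
For every even $d\ge 6$ we construct an irreducible admissible supersingular modulo $p$ representation of $\GL_2(F)$ whose image under Scholze's Lubin--Tate functor contains an irreducible Galois representation of dimension $d$.
The Galois representation is read off from a periodic sequence of pro-$p$-Iwahori invariant vectors.
It also occurs in the modulo $p$ \'etale cohomology of the first Drinfeld covering.
\end{abstract}
\maketitle

\section{Introduction}
Let $F$ be a finite extension of $\Q_p$ with residue field $\F_q$, $q=p^f$, and ramification index $e$.
The classification of irreducible admissible modulo $p$ representations of a reductive group over $F$ reduces to the supersingular ones \cite{BL94,AHHV17}.
Abe \cite{Abe19} proved the parallel theorem for modules over the pro-$p$-Iwahori Hecke algebra.
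On the Hecke side the supersingular objects are known, and for $\GL_n$ the simple ones of dimension $n$ match the irreducible Galois representations of dimension $n$ \cite{Vig05,Oll10,GK20}.
On the group side there is such a matching for $\GL_2(\Q_p)$ \cite{Bre03}.
For larger fields, $\GL_2(F)$ has far more supersingular representations than there are two-dimensional Galois representations \cite{BP12,She22,Sch23}.
One wants to know which Galois representations belong to the extra ones.

Scholze \cite{Sch18} gave this question a precise form.
From the Lubin--Tate tower he constructed a purely local functor $\pi\mapsto\cS^1(\pi)$ from admissible representations of $\GL_2(F)$ to representations of $\Gal_F\times D^\times$, where $D$ is the quaternion division algebra over $F$.
On modulo $p$ automorphic forms it recovers the expected two-dimensional Galois representation.
For $F=\Q_p$ it is studied in \cite{Pas22,HW24,CDN23}.
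In that case Colmez, Dospinescu and Nizio\l{} proved, for $p\geq5$, that no irreducible modulo $p$ Galois representation of dimension greater than two embeds in the cohomology of a Drinfeld covering \cite[Th\'eor\`eme 0.3]{CDN23}.
They ask what remains of their results for $F\ne\Q_p$, and show that admissibility fails.
One could still hope that $\cS^1$ attaches a two-dimensional parameter to every supersingular representation, in a many-to-one way.
Our main theorem shows that it does not.

\begin{thm}\label{thm:main}
Assume that $p$ is odd and $F\neq\Q_p$.
For every even integer $d\ge6$ there is an irreducible admissible supersingular representation $\pi$ of $\GL_2(F)$ over $\overline\F_p$, defined over a finite field, such that $\cS^1(\pi)$ contains an irreducible representation $\rho$ of $\Gal_F$ of dimension $d$.
The restriction of $\rho$ to the Weil group embeds in $H^1_\et(\cM_1,\F_p)\otimes\overline\F_p$, where $\cM_1$ is the first Drinfeld covering over $\mathbb{C}_p$.
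\end{thm}

The theorem comes from a rule which computes $\rho$ from $\pi$.
We define certain linear relations between pro-$p$-Iwahori invariant vectors, called \emph{steps} (Definition~\ref{defn:step}).
Each step carries one of the words
\begin{equation}\label{eq:words}
1,\ 01,\ \dots,\ 0^{f-1}1,\qquad\text{or}\qquad 21\quad(\text{if $f=1$ and $e\ge2$}).
\end{equation}
An infinite chain of steps gives a sequence of digits $\varepsilon_0\varepsilon_1\dots$, hence a number $\tau=\sum_k\varepsilon_kp^{-k-1}$.
Under mild hypotheses, inertia acts on a line in $\cS^1(\pi)$ as it does on $\varpi^{-\tau/2}$, up to a character of order dividing $2(q-1)$ (Theorem~\ref{thm:character}).
Here $\varpi$ is a uniformizer.
Conversely, every periodic sequence of the words \eqref{eq:words} occurs in an irreducible admissible representation (Proposition~\ref{prop:existence}).
The list \eqref{eq:words} has a single entry exactly when $F=\Q_p$.
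For all other fields the period can be made as long as we like, and the dimension of $\rho$ grows with it.

The rule also restricts automorphic representations: in them a periodic chain must have period dividing $2f$ (Corollary~\ref{cor:automorphic}).
In particular the representations of Theorem~\ref{thm:main} are not automorphic.

The proof takes place on a double covering $Y$ of Drinfeld's half-plane.
The reduction of $Y$ is a tree of copies of the curve $w^2=z-z^q$, with nodes of thickness $u=\varpi^{1/2}$.
An invariant vector of $\pi$ defines a polar part at a node, and so a class in the coherent cohomology of $Y$ with coefficients in $\pi$.
In Section~\ref{sec:frob} we follow this class under Frobenius.
After at most $f$ applications it dies on its own component and reappears, multiplied by $u$, on the neighbouring ones.
The number of applications can be chosen anew at each vertex by choosing $\pi$.
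We obtain classes with $\varphi(y_k)=u^{\varepsilon_k}y_{k+1}$.
In Section~\ref{sec:galois} we transfer them to \'etale cohomology by Scholze's comparison theorem, where these equations determine the action of inertia.

Several ingredients are taken from earlier work.
The construction of admissible representations from diagrams is due to Pa\v{s}k\=unas and Breuil--Pa\v{s}k\=unas \cite{Pas04,BP12}.
Our diagrams are close to the cyclic modules of Sheth \cite{She22} and Schein \cite{Sch23}, and the step used for ramified fields resembles the extra invariants found in \cite{Sch14}.
Breuil \cite{Bre11} attached $(\varphi,\Gamma)$-modules to cycles of weights by a different functor.
The reduction of the first Drinfeld covering goes back to Teitelbaum \cite{Tei90}, and Pan \cite{Pan17} used it to study Galois representations when $F=\Q_p$.
Equations of the form $\varphi(y_k)=a_ky_{k+1}$ are familiar from Raynaud's group schemes \cite{Ray74}.

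We do not treat $p=2$.
We find a subrepresentation of $\cS^1(\pi)$ and do not compute all of it.
We also do not classify the supersingular representations.

\section{Notation and Preliminaries}
\subsection{Notation}
Throughout, $p$ is odd.
Let $\cO$ be the ring of integers of $F$, and $\breve F$ the completion of its maximal unramified extension.
Put $C=\mathbb{C}_p$.
Let $\fm$ be the maximal ideal of $\cO_C$ and $k=\overline\F_p$ the residue field.
We normalize the valuation by $\val(\varpi)=1$, so $\val(p)=e$.

Let $I_F\subset\Gal_F$ be the inertia group and $I'\subset I_F$ the subgroup fixing $\varpi^{1/(2(q-1))}$.
For $t\in\Q$ let $\psi_t\colon I_F\to k^\times$ be the character $g\mapsto g(\varpi^t)/\varpi^t\bmod\fm$.
It is trivial if and only if $t\in\Z[1/p]$.
If a character $\psi$ of $I_F$ occurs in an irreducible representation $\rho$ of $\Gal_F$ over $k$, then $\dim\rho$ is the least $r\ge1$ with $\psi^{q^r}=\psi$.

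Put $G=\GL_2(F)$ and $K=\GL_2(\cO)$.
Let $I\subset K$ be the group of matrices which are \emph{lower} triangular modulo $\varpi$, and $I(1)$ its pro-$p$ Sylow subgroup.
The element $\omega=\left(\begin{smallmatrix}0&\varpi\\1&0\end{smallmatrix}\right)$ normalizes $I$.
Put
\[
G^1=\{g\in G\mid\det g\in1+\varpi\cO\},\quad K_0=K\cap G^1,\quad K_1=\omega K_0\omega^{-1},\quad I_0=K_0\cap K_1 .
\]
If $f=1$ and $e\ge2$, then $\cO/\varpi^2=\F_p[\varpi]/\varpi^2$.
In this case $\Lambda\subset\widehat\Lambda\subset K$ denote the inverse images of the subgroups $\SL_2(\F_p)\subset\GL_2(\F_p)$ of $\GL_2(\cO/\varpi^2)$.

Unless otherwise stated, a representation of $G$ is a smooth representation of $G/\varpi^\Z$ over a finite field $E\supset\F_q$.
Subquotients of admissible representations are admissible, since $F$ has characteristic zero.
Unadorned tensor products are over $\F_p$.

\subsection{Injective envelopes}
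We call a representation of $G$ \emph{injective} if it is admissible and its restriction to $K$ is an injective smooth representation.
If $\Pi$ is injective and $J$ is one of $K_0,K_1,I_0$, then $M\mapsto(M\otimes\Pi)^J$ is exact on smooth $\F_p$-representations of $J$.
The following is the construction of \cite[Section 9]{BP12}; we recall the proof because our coefficient field is finite.

\begin{lem}\label{lem:envelope}
Let $X_0$ be an admissible representation of $K$ over $E$.
Let $X_1\subset X_0$ be an $I$-stable subspace on which the action of $I$ is extended to $\widetilde I=\langle I,\omega\rangle/\varpi^\Z$.
Then an injective envelope $\Pi$ of $X_0$ carries an action of $G/\varpi^\Z$ extending both actions.
In particular, every admissible representation of $G$ has an essential embedding into an injective one.
\end{lem}
\begin{proof}
The order of $\widetilde I/I(1)$ is prime to $p$.
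Hence an injective envelope $J$ of $X_1$ over $\widetilde I$ is also one over $I$, and $\Pi|_I=J\oplus J'$ with $X_1\subset J$.
For a character $\xi$ of $I$, the representations $\Ind_I^K\xi$ and $\Ind_I^K\xi^\omega$ have the same composition factors.
So $\xi$ and $\xi^\omega$ have the same multiplicity in $\Pi^{I(1)}$.
This holds for $J^{I(1)}$, hence for $J'^{I(1)}$.
Therefore the action of $I$ on $J'^{I(1)}$, and then on its injective envelope $J'$, extends to $\widetilde I$.
Finally $G/\varpi^\Z$ is the amalgam of $K$ and $\widetilde I$ along $I$.
\end{proof}

\subsection{Scholze's functor}\label{subsec:scholze}
Let $\cM$ be the Lubin--Tate space of height two and infinite level over $C$.
It is isomorphic to the Drinfeld space of infinite level, compatibly with the actions of $G\times D^\times$ and of the Weil group $W_F$ \cite{FGL08,SW13}.
It is a $G$-torsor over $\PP^1_C$ and a $D^\times$-torsor over Drinfeld's half-plane $\Omega$.
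The set $\pi_0(\cM)$ is an $F^\times$-torsor on which $G$, $D^\times$ and $W_F$ act through the determinant, the reduced norm and the reciprocity map, up to inversion; see \cite{Str08} and the introduction of \cite{CDN20}.
We put $\cM_1=\cM/(1+\mathfrak p_D)$, where $\mathfrak p_D$ is the maximal ideal of $\cO_D$.

A smooth representation $\pi$ descends to an \'etale sheaf $\mathcal F_\pi$ on $\PP^1_C$, and $\cS^i(\pi)=H^i_\et(\PP^1_C,\mathcal F_\pi)$.
These functors have long exact sequences and commute with direct sums.
For admissible $\pi$ we use the following results \cite[Theorems 1.1 and 3.2, Proposition 4.7]{Sch18}.
\begin{itemize}
\item[(S1)] $\cS^i(\pi)$ is a discrete module over $\Gal_F\times D^\times$.
\item[(S2)] The natural map $\alpha\colon\cS^i(\pi)\otimes\cO_C/p\to H^i_\et(\PP^1_C,\mathcal F_\pi\otimes\cO^+/p)$ has kernel and cokernel killed by $\fm$.
\item[(S3)] $\cS^0(\pi)=\pi^{\SL_2(F)}$, and elements of $D^\times$ of reduced norm one act trivially on it.
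\end{itemize}

Let $\mu\subset\cO_D^\times$ be the group of $(q+1)$-th roots of unity in an unramified quadratic subfield, and $\sgn$ its quadratic character.
By (S3), the functor $\pi\mapsto\cS^1(\pi)^{\sgn}$ of $\sgn$-eigenspaces is left exact on admissible representations.

\subsection{A double covering of the half-plane}\label{subsec:cover}
Put $H=(1+\mathfrak p_D)\mu^2$.
The group $G$ permutes the connected components of $\cM/H$ transitively, with stabilizer $G^1$.
Fix a component $Y$.
It is a connected double covering of $\Omega$ with group $\mu/\mu^2$.
Its inverse image $Y_\infty\subset\cM$ is an $H$-torsor over $Y$, and $Y_\infty/G^1=\PP^1_C$.

The group $G$ acts on the coordinate $z$ of $\Omega$ by homographies.
Put
\[
z'=\varpi/z,\qquad h=1-z^{q-1},\qquad h'=1-z'^{q-1},\qquad u=\varpi^{1/2}.
\]
Let $\Omega_{01}$ be the affinoid with ring of power-bounded functions $\cO_C\langle z,z',1/h,1/h'\rangle/(zz'-\varpi)$.
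It lies over a closed edge of the Bruhat--Tits tree.
Let $\Omega_0=\{|z|=1\}$ and $\Omega_1=\{|z'|=1\}$ be the parts over the two vertices, and let $Y_{01},Y_0,Y_1$ be the inverse images in $Y$.
Their stabilizers in $G^1$ are $I_0,K_0,K_1$.
The $G^1$-translates of $Y_{01}$ cover $Y$, and two distinct translates are disjoint or meet in a translate of $Y_0$ or $Y_1$.

\begin{lem}\label{lem:equation}
There are functions $w,w'$ on $Y_{01}$, fixed by $I'$, with
\[
w^2=zhh',\qquad w'^2=z'hh',\qquad ww'=uhh'.
\]
They define a semistable formal model of $Y_{01}$.
\end{lem}
\begin{proof}
The affinoid $\Omega_{01}$ is $\PP^1_C$ minus $2q$ open discs.
A double covering of it is obtained by taking the square root of a unit, and is determined by the parities of the orders of this unit along the discs.
These parities record whether $Y$ splits over the open annuli of the adjacent edges.
As $G^1$ is transitive on edges, they are all equal.
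If they were even, $Y$ would split over every closed edge, hence over $\Omega$.
So they are odd, like those of $zhh'$.
Thus $Y_{01}$ is given by $w^2=zhh'$, and we put $w'=uhh'/w$.

The component $Y$ is defined over $\breve F(\varpi^{1/(q-1)})$.
Over this field the two coverings differ by a constant quadratic twist, which $I'$ kills.
After adjoining a square root of $hh'$, which is \'etale, the model is the pullback of $\{tt'=u\}\to\{zz'=\varpi\}$, $z=t^2$, $z'=t'^2$.
So it is semistable.
\end{proof}

Put $R=\cO_{\breve F}[u]/p=k[u]/(u^{2e})$.
Reduce the model of Lemma~\ref{lem:equation}, taken over $\cO_{\breve F}[u]$, modulo $p$.
Let $A$, $B_0$, $B_1$ be the modules of functions on the reductions of $Y_{01},Y_0,Y_1$ which are odd for the deck transformation.
They are free over $R$.
After $\otimes_R\cO_C/p$ they give the odd parts of $\cO^+(Y_{01})/p$, $\cO^+(Y_0)/p$ and $\cO^+(Y_1)/p$.

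Put $\overline B=B_0/u$.
This is the space of odd functions on the smooth projective curve $w^2=z-z^q$ with poles only at the $q+1$ branch points.
Let $\overline B_\reg=k[z,1/h]w$ be the subspace of those with no pole at $z=0$.
Since $h'\equiv1\bmod u^4$ on $Y_0$, we have $B_0/u^4=(R/u^4)\otimes_k\overline B$, compatibly with products.
We use this to view elements of $\overline B$ in $B_0/u^4$.

Put $j=(q+1)/2$.
The group $K_0$ acts on $B_0/u^2$ through $\SL_2(\F_q)$, by
\begin{equation}\label{eq:action}
g^{-1}z=\frac{az+b}{cz+d},\qquad g^{-1}w=\frac{w}{(cz+d)^j}\qquad\text{for } g=\begin{pmatrix}a&b\\c&d\end{pmatrix}.
\end{equation}
Indeed, this formula lifts the action on $z$, and a lift is unique because $K_0$ has no quadratic character.
By Hensel's lemma the actions of $K_0,K_1,I_0$ preserve $B_0,B_1,A$.
If $f=1$ and $e\ge2$, then $\Lambda$ acts on $B_0/u^4$ by the same formula.
The involution $\iota\colon z\leftrightarrow z'$, $w\leftrightarrow w'$ lifts $\omega$.
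By uniqueness of lifts it intertwines the actions of $K_0$ and $K_1$.

\begin{lem}\label{lem:local}
Let $U$ be $Y_{01}$, $Y_0$ or $Y_1$.
The map $\cO^+(U)/p\to(\cO^+/p)(U_\et)$ is injective, and its cokernel is killed by every element of valuation greater than $e/(p-1)$.
\end{lem}
\begin{proof}
Injectivity is clear, and it makes the second assertion \'etale local on the formal model.
So let $U$ be the generic fibre of $\operatorname{Spf}T$, with $T$ \'etale over $\cO_C\langle t,t'\rangle/(tt'-u)$.
The cokernel is the $p$-torsion of $H^1(U_{\text{pro\'et}},\widehat\cO^+)$.
Up to $\fm$-torsion this cohomology group is $H^1(\Z_p,T_\infty)$, where $T_\infty$ is the perfectoid covering obtained by extracting $p$-power roots of $t$ and $t'$.
The latter group is the direct sum of $T$ and a module killed by $\zeta_p-1$; see \cite[Section 3]{CK19}.
Finally $\val(\zeta_p-1)=e/(p-1)$.
\end{proof}

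\section{Chains of invariant vectors}\label{sec:frob}
\subsection{Steps}
Let $P_m$ be the space of polynomials over $\F_q$ in $z$ of degree at most $m$.
The group $K$ acts on it through $\GL_2(\F_q)$, by $(g^{-1}\Theta)(z)=(cz+d)^m\Theta(\frac{az+b}{cz+d})$.
For odd $m$, the map $\Theta\mapsto\Theta/w^m$ from $P_{mj}$ to $\overline B$ is $K_0$-equivariant by \eqref{eq:action}.
For $n\ge1$ put $r_n=(p^n+1)/2$.
Then
\begin{equation}\label{eq:rn}
r_n<p^n,\qquad r_n(q+1)>p^nj .
\end{equation}

For a representation $\pi$ put $V=\F_q\otimes\pi$, and let $\sigma$ be the Frobenius of the first factor.
We view elements of $P_m\otimes\pi=P_m\otimes_{\F_q}V$ as polynomials with coefficients in $V$.
Put
\[
V^+=\{v\in V\mid gv=d^jv\text{ for all }g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in I_0\}\subset V^{I(1)} .
\]

\begin{defn}\label{defn:step}
Let $v,v^+\in V$.
\begin{enumerate}
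\item Let $1\le n\le f$.
We call $v\to v^+$ a \emph{step of type $n$} if there is $\Theta\in(P_{p^nj}\otimes\pi)^{K_0}$ with
\[
\Theta\equiv\sigma^n(v)+\omega(v^+)z^{r_n}\pmod{z^{r_n+1}}.
\]
Its \emph{word} is $0^{n-1}1$.
\item Assume $f=1$ and $e\ge2$.
We call $v\to v^+$ a \emph{step of type $*$} if there are a step $v\to v'$ of type $1$, a vector $v''$, and polynomials $\Theta_1\in(P_j\otimes\pi)^{K_0}$ and $\Theta_2\in(P_{pj}\otimes\pi)^{\Lambda}$ with
\[
\Theta_1\equiv v'+\omega(v'')z\pmod{z^2},\qquad\Theta_2\equiv v''+\omega(v^+)z^{r_1}\pmod{z^{r_1+1}}.
\]
Its word is $21$.
\end{enumerate}
A \emph{chain} is an infinite sequence of steps $v_0\to v_1\to\cdots$ with $v_0\in V^+$ and all $v_i\ne0$.
Its \emph{digits} $\varepsilon_0,\varepsilon_1,\dots$ are obtained by concatenating the words of the steps.
\end{defn}

\begin{rem}\label{rem:zero}
If $v=0$ in (1), then $\Theta$ vanishes to order $r_n$ at all $q+1$ points of $\PP^1(\F_q)$, so $\Theta=0$ by \eqref{eq:rn}.
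Likewise $v'=0$ implies $\Theta_1=0$, and $v''=0$ implies $\Theta_2=0$.
Now let $\pi'\subset\pi$ be a subrepresentation with $v\in\F_q\otimes\pi'$.
Applying this remark to $\pi/\pi'$ shows that all the data of a step starting at $v$ lie in $\F_q\otimes\pi'$.
\end{rem}

\subsection{The module of polar parts}
Let $\Pi$ be an injective representation and $V=\F_q\otimes\Pi$.
Put $\cP=(B_0\oplus B_1)/A$, where $A$ is embedded by restriction, and write $[x_0,x_1]$ for the class of $(x_0,x_1)$.
Odd functions vanish at the node of the special fibre, so $A/u=\overline B_\reg\oplus\iota\overline B_\reg$.
Hence $\cP$ is free over $R$, and $\cP/u$ is the space of pairs of polar parts at $z=0$ and $z'=0$.
Define
\[
\widetilde N=(\cP\otimes\Pi)^{I_0},\qquad
N=N(\Pi)=\operatorname{coker}\Bigl((B_0\otimes\Pi)^{K_0}\oplus(B_1\otimes\Pi)^{K_1}\to\widetilde N\Bigr).
\]
Raising functions to the $p$-th power gives a semilinear operator $\varphi$ on these modules; on $\overline B\otimes_{\F_q}V$ it is $x\otimes v\mapsto x^p\otimes\sigma(v)$.
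The involution $\iota\otimes\omega$, which we denote by $\iota$ again, commutes with $\varphi$.

\begin{lem}\label{lem:free}
The $R$-module $N$ is free.
Modulo $u^3\cP$ we have
\[
[zx,0]\equiv0\quad(x\in\overline B_\reg),\qquad[w,0]\equiv-u[0,1/w'] .
\]
\end{lem}
\begin{proof}
By exactness of invariants, the source and target of the map defining $N$ are free, and their formation commutes with reduction modulo $u$.
An invariant element of $\overline B\otimes\Pi$ without a pole at $z=0$ has no pole at all.
Being odd, it is zero.
So the map is injective modulo $u$, and its cokernel is free.

On $Y_1$ we have $w=uw'/z'$ and $z=u^2/z'$.
Thus $zx$ lifts to an element of $A$ whose restriction to $Y_1$ is divisible by $u^3$, and $[w,0]=-u[0,w'/z']$.
Modulo $u^4$, the function $w'/z'-1/w'$ equals $-z'^{q-2}w'/h'$.
The first congruence and $\iota$ now give the second.
\end{proof}

By \eqref{eq:action}, a vector $v\in V$ lies in $V^+$ if and only if $[w^{-1}v,0]$ is $I_0$-invariant modulo $u$.
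In that case there is $y\in\widetilde N$ with $y\equiv[w^{-1}v,0]\bmod u$.
We call any such $y$ a \emph{lift} of $v$.

\subsection{The action of Frobenius}
\begin{lem}\label{lem:key}
Let $y\in\widetilde N$ satisfy $y\equiv[\eta,0]\bmod u$ with $\eta\in\overline B\otimes\Pi$, and let $n\ge1$.
Let $\Phi\in\overline B\otimes\Pi$ be invariant under a subgroup of $K_0$ which is transitive on the branch points.
Assume that
\[
\Phi\equiv\varphi^n(\eta)+w\,\omega(v^+)\pmod{z\overline B_\reg\otimes\Pi}
\]
for some $v^+\in V$.
\begin{enumerate}
\item We have $v^+\in V^+$, and $\varphi^n(y)=u\,\iota(y^+)$ in $N$ for some lift $y^+$ of $v^+$.
\item If $v^+\ne0$, then $\varphi^m(y)\notin uN$ for $0\le m<n$.
\end{enumerate}
\end{lem}
\begin{proof}
The polar part of $\varphi^n(\eta)$ at $z=0$ is $I_0$-invariant, and the polar parts of $\Phi$ are its translates.
So $g\Phi-\Phi$ has no poles for $g\in K_0$, and $\Phi$ is $K_0$-invariant.
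It is then invariant in $(B_0/u^2)\otimes\Pi$.
Choose $\widetilde\Phi\in(B_0\otimes\Pi)^{K_0}$ with $\widetilde\Phi\equiv\Phi\bmod u^2$.
As $p\ge3$, we have $\varphi^n(y)\equiv[\varphi^n(\eta),0]\bmod u^3$.
Lemma~\ref{lem:free} gives
\begin{equation}\label{eq:key}
\varphi^n(y)-[\widetilde\Phi,0]\equiv u[0,\omega(v^+)/w']-[\widetilde\Phi-\Phi,0]\pmod{u^3}.
\end{equation}
The left side lies in $\widetilde N$ and is zero modulo $u$.
So it equals $u\,\iota(y^+)$ with $y^+\in\widetilde N$, and $y^+\equiv[w^{-1}v^+,0]\bmod u$.
This proves (1).

Suppose $\varphi^m(y)\in uN$ with $m<n$.
Then some $\Phi'\in(\overline B\otimes\Pi)^{K_0}$ is congruent to $\varphi^m(\eta)$ modulo $\overline B_\reg\otimes\Pi$.
The $p$-th power map sends $\overline B_\reg$ into $z\overline B_\reg$.
Hence $\Phi-\varphi^{n-m}(\Phi')$ is invariant and congruent to $w\,\omega(v^+)$ modulo $z\overline B_\reg\otimes\Pi$.
It has no poles, so it is zero, and $v^+=0$.
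\end{proof}

\begin{prop}\label{prop:frobenius}
Let $v\to v^+$ be a step with $v\in V^+$ and word $\varepsilon_0\dots\varepsilon_{l-1}$.
Then $v^+\in V^+$.
For every lift $y_0$ of $v$ there are $y_1,\dots,y_l\in\widetilde N$ such that $\iota(y_l)$ is a lift of $v^+$ and
\[
\varphi(y_k)=u^{\varepsilon_k}y_{k+1}\quad\text{in $N$}\qquad(0\le k<l).
\]
If $v^+\ne0$, then $y_k\notin uN$ for $0\le k<l$.
\end{prop}
\begin{proof}
In $\overline B$ we have $z^{r_n}/w^{p^n}=w/h^{r_n}\equiv w\bmod z\overline B_\reg$.
So for a step of type $n$, Lemma~\ref{lem:key} applies to $\eta=w^{-1}v$ and $\Phi=\Theta/w^{p^n}$.
We take $y_k=\varphi^k(y_0)$ for $k<n$ and $y_n=\iota(y^+)$.

Now consider a step of type $*$.
Apply \eqref{eq:key} to the step $v\to v'$ of type $1$.
Write $\widetilde\Phi\equiv\Phi+u^2\Phi_1\bmod u^3$ with $\Phi_1\in\overline B\otimes\Pi$.
Both $\widetilde\Phi$ and $\Phi$ are $\Lambda$-invariant modulo $u^4$, so $\Phi_1$ is $\Lambda$-invariant.
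Choose $\widetilde\Psi\in(B_1\otimes\Pi)^{K_1}$ congruent modulo $u^2$ to $\iota(\Theta_1/w)$.
We have
\[
\iota(\Theta_1/w)\equiv\omega(v')/w'+w'v''\pmod{z'\,\iota\overline B_\reg\otimes\Pi}.
\]
Hence \eqref{eq:key} and Lemma~\ref{lem:free} give
\[
\varphi(y_0)-[\widetilde\Phi,u\widetilde\Psi]\equiv u^2[w^{-1}v''-\Phi_1,0]\pmod{u^3}.
\]
Note that $u^2\ne0$, since $e\ge2$.
So the left side is $u^2y_1$, where $y_1\in\widetilde N$ is congruent modulo $u$ to $[\eta,0]$ with $\eta=w^{-1}v''-\Phi_1$.
Lemma~\ref{lem:key} applies to $y_1$, with $n=1$ and the $\Lambda$-invariant function $\Theta_2/w^p-\varphi(\Phi_1)$.
It gives $y_2$.
If $v^+\ne0$, then $v'\ne0$ by Remark~\ref{rem:zero}, and part (2) of the lemma applies to both $y_0$ and $y_1$.
\end{proof}

\subsection{Construction of representations}
\begin{prop}\label{prop:existence}
Given a periodic sequence of types, there are a finite field $E$ and an absolutely irreducible admissible representation over $E$ containing a chain with these types.
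\end{prop}
\begin{proof}
For each type we first construct a finite-dimensional pair $X_1\subset X_0$ over $\F_q$ as in Lemma~\ref{lem:envelope}, and two $I$-eigenvectors $\mathbf a,\mathbf b\in X_0$ which are linearly independent modulo $X_1$.

\emph{Type $n$.}
Let $M_n$ be the space of $\Theta\in P_{p^nj}$ such that $g\Theta$ is constant modulo $z^{r_n}$ for all $g\in K$.
Let $Q_n$ be its dual, and $\lambda_i\in Q_n$ the coefficient of $z^i$.
Take $X_0=Q_n$, $X_1=0$, $\mathbf a=\lambda_0$ and $\mathbf b=\lambda_{r_n}$.
The canonical element of $M_n\otimes_{\F_q}Q_n$ is $K$-invariant and congruent to $\mathbf a+\mathbf bz^{r_n}$ modulo $z^{r_n+1}$.

Since $(cz+d)^{p^nj}$ is constant modulo $z^{p^n}$ and $r_n<p^n$, both vectors are $I$-eigenvectors.
Their characters on $I_0$ are $d^{p^nj}$ and $d^{p^nj-2r_n}=d^{-j}$.
They are independent, because $M_n$ contains $1$ and
\[
\Theta_0=(z^q-z)^{r_n}-z^{qr_n}.
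\]
To see that $\Theta_0\in M_n$, it is enough to test at each point of $\PP^1(\F_q)$.
At finite points the condition is clear.
At $\infty$ the order of vanishing is at least $p^nj-q(r_n-1)-1=r_n-1+(q-1)/2\ge r_n$.

\emph{Type $*$.}
Here $q=p$.
By Remark~\ref{rem:zero}, $Q_1$ is generated by $\lambda_0$, so it is a quotient of a principal series of $\GL_2(\F_p)$, which has length two.
The space $M_1$ contains the $p$-th powers of $P_j$, and $\Theta_0$ is not a $p$-th power.
So $Q_1$ is reducible, and it is the whole principal series.

Let $L$ be the dual of $P_j$, with coefficient functionals $\ell_0,\ell_1$.
Twist $L$ by a power of $\det$ so that $\ell_0$ has the character of $\lambda_{r_1}$ conjugated by $\omega$.
The span of $\ell_0,\ell_1$ is $I$-stable.
Let $W$ be its conjugate by $\omega$, with basis $\omega\ell_0,\omega\ell_1$.
Let $Q^\sharp$ be the pushout of $Q_1$ and $\Ind_I^KW$ along $\Ind_I^K(\F_p\,\omega\ell_0)$, with $\omega\ell_0$ identified with $\lambda_{r_1}$.
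Then $Q_1\subset Q^\sharp$, and $Q^\sharp/Q_1$ is the principal series generated by $\omega\ell_1$.

The conjugate of $\widehat\Lambda\cap I$ by $\omega$ is diagonal modulo $\varpi$.
So $\omega\ell_1$ is an eigenvector of $\widehat\Lambda\cap I$, with character $d^{2-j}=d^j$ on $\Lambda\cap I$.
Hence there is a $\widehat\Lambda$-equivariant map $\theta$ from a twist of $Q_1$ to $Q^\sharp$ with $\theta(\lambda_0)=\omega\ell_1$.
It induces an isomorphism onto $Q^\sharp/Q_1$.
Take
\[
X_0=Q^\sharp\oplus L,\quad X_1=\langle\ell_0,\ell_1,\omega\ell_0,\omega\ell_1\rangle,\quad\mathbf a=\lambda_0\in Q_1,\quad\mathbf b=\theta(\lambda_{r_1}).
\]
Then $\mathbf a$ and $\mathbf b$ are independent modulo $X_1$.
In any representation containing this pair, $\mathbf a\to\omega\mathbf b$ is a step of type $*$, with $v'=\ell_0$ and $v''=\omega\ell_1$.
By Lemma~\ref{lem:envelope} there is an injective such representation, and Proposition~\ref{prop:frobenius} shows that $I(1)$ fixes $\mathbf b$.
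As $\mathbf b$ is an eigenvector of $\widehat\Lambda\cap I$, it is an $I$-eigenvector.
The characters of $\mathbf a$ and $\mathbf b$ on $I_0$ are $d^j$ and $d^{-j}$.

\emph{Gluing.}
Let $s_i$ be the total length of the words before the $i$-th step.
Take the pair attached to the $i$-th type, let $x\in\F_q$ act on it as $x^{p^{s_{i+1}}}$, and twist it by $\det^{m_i}$.
Call the result $(X_0^i,X_1^i,\mathbf a_i,\mathbf b_i)$.
On $I_0$, the vector $\mathbf a_i$ has character $d^{jp^{-s_i}}$ and $\mathbf b_i$ has character $d^{-jp^{-s_{i+1}}}$.
So we can choose the $m_i$ successively so that the characters of $\mathbf b_i$ and $\mathbf a_{i+1}$ on $I$ are conjugate by $\omega$.

The data are periodic in $i$, because $s_i$ matters only modulo $f$ and $m_i$ only modulo $q-1$.
Let $i$ run over a period, and apply Lemma~\ref{lem:envelope} to
\[
\bigoplus_i(X_1^i\oplus\F_q\mathbf a_i\oplus\F_q\mathbf b_i)\subset\bigoplus_iX_0^i ,
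\]
where $\omega$ exchanges $\mathbf b_i$ and $\mathbf a_{i+1}$.
We get an admissible representation $\Pi$ over $\F_q$.

The decomposition of $\F_q\otimes\F_q$ gives additive $G$-equivariant injections $\kappa_s\colon\Pi\to\F_q\otimes\Pi$, for $s\in\Z/f$, with $\kappa_s(xv)=x^{p^s}\kappa_s(v)$ and $\sigma\kappa_s=\kappa_{s+1}$.
The map $\kappa_{s_{i+1}}$ is linear for the original $\F_q$-structure of $X_0^i$.
So the vectors $v_i=\kappa_{s_i}(\mathbf a_i)$ form a periodic chain with the given types.

Let $\pi$ be an irreducible quotient of the subrepresentation generated by $\mathbf a_0$.
By Remark~\ref{rem:zero} and periodicity, the $v_i$ have non-zero images and form a chain in $\pi$.
Since $\pi$ is admissible, its endomorphism ring is a finite field $E$, and $\pi$ is absolutely irreducible over $E$.
\end{proof}

\section{Galois representations}\label{sec:galois}
\subsection{From polar parts to \'etale cohomology}
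For an injective $\Pi$ put $\mathcal G=\mathcal F_\Pi\otimes\cO^+/p$ and $\mathcal H(\Pi)=H^1_\et(\PP^1_C,\mathcal G)$.
The Frobenius of $\cO^+/p$ induces an operator $\varphi$ on $\mathcal H(\Pi)$.

\begin{prop}\label{prop:class}
There is a map $\cl\colon N(\Pi)\to\mathcal H(\Pi)$, functorial in $\Pi$, linear over $R$ and $E$, and commuting with $\varphi$.
Its image is fixed by $I'$ and $H$, and $\mu$ acts on it by $\sgn$.
If $\Pi^{\SL_2(F)}=0$, $y\notin uN$ and $b\cl(y)=0$ with $b\in\cO_C$, then $\val(b)\ge e-e/(p-1)$.
\end{prop}
\begin{proof}
By exactness, an element of $\widetilde N$ is represented by an $I_0$-invariant pair $(x_0,x_1)$.
Translating by $G^1$ gives a section $x_{s,a}$ of $\cO^+/p\otimes\Pi$ over $Y_s$ for each vertex $s$ and edge $a\ni s$.
Here $Y_s$ and $Y_a$ are the parts of $Y$ over $s$ and over the closed edge $a$.
The differences $x_{s,a}-x_{s,a'}$ form a $G^1$-invariant \v{C}ech cocycle for the covering $\{Y_a\}$.
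Pull it back to $Y_\infty$.
The quotient by $I_0$ of the inverse image of $Y_{01}$ is an \'etale covering of $Y_\infty/G^1=\PP^1_C$, and we obtain a class in $\mathcal H(\Pi)$.

This class is zero if and only if $x_{s,a}=g_a-g_s$ for a $G^1$-invariant family of sections $g_a,g_s$ over the inverse images of $Y_a,Y_s$ in $Y_\infty$.
In particular it depends only on the image of $(x_0,x_1)$ in $N$.
The cocycle consists of odd functions on $Y$ which are fixed by $I'$.
This gives the stated properties of $\cl$.

Suppose $b\cl(y)=0$, and write $bx_{s,a}=g_a-g_s$ as above.
For $\gamma\in H$, the sections $\gamma g_a-g_a$ and $\gamma g_s-g_s$ glue to an element of $H^0(\PP^1_C,\mathcal G)$.
This group is killed by $\fm$, by (S2) and (S3).
So after multiplication by any $b'\in\fm$ the family $g$ descends to $Y$.
By Lemma~\ref{lem:local}, after a further multiplication by any $b''$ of valuation greater than $e/(p-1)$, it comes from an invariant family in $\cO^+(Y_a)/p\otimes\Pi$ and $\cO^+(Y_s)/p\otimes\Pi$.
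Taking odd parts, we get $bb'b''y=0$ in $N\otimes_R\cO_C/p$.
As $N$ is free and $y\notin uN$, we have $\val(bb'b'')\ge e$.
\end{proof}

For $x\in\mathcal H(\Pi)$ put $t(x)=e-\inf\{\val(b)\mid b\in\cO_C,\ bx=0\}\in[0,e]$.
The module $\cS^1(\Pi)\otimes\cO_C/p$ has no non-zero element killed by $\fm$.
So the map $\alpha$ of (S2) is injective, and its image contains $\fm\mathcal H(\Pi)$.
On $\cS^1(\Pi)\otimes\cO_C/p$ the function $t$ is the least valuation of a coordinate, and $\alpha$ commutes with $\varphi$.
Applying this to $bx$ with $\val(b)>0$ small gives
\begin{equation}\label{eq:t}
t(\varphi x)=\min(pt(x),e),\qquad t(ux)=\min(t(x)+\tfrac12,e).
\end{equation}
Moreover $t(x+x')=\min(t(x),t(x'))$ if $t(x)\ne t(x')$.

Assume $t=t(x)<e$.
Then $t\in\Q$, and for small $\val(b)>0$ we can write $bx=\alpha(b\varpi^tx')$.
The reduction of $x'$ modulo $\fm$ is a non-zero element of $\cS^1(\Pi)\otimes k$ which does not depend on $b$.
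We call it the \emph{leading term} of $x$.
If $I'$ fixes $x$, then $I'$ acts on the leading term by $\psi_t^{-1}$.

\subsection{The character attached to a chain}
\begin{thm}\label{thm:character}
Let $\pi$ be an admissible representation over $E$ with $\pi^{\SL_2(F)}=0$.
Consider a chain in $\pi$ whose digits satisfy $\varepsilon_k<e$ for infinitely many $k$, and put $\tau=\sum_{k\ge0}\varepsilon_kp^{-k-1}$.
\begin{enumerate}
\item The number $\tau$ is rational.
The space $\cS^1(\pi)^{\sgn}\otimes k$ contains an irreducible representation $\rho$ of $\Gal_F$ in which a character $\psi$ of $I_F$ occurs such that $(\psi\psi_{\tau/2})^{2(q-1)}=1$.
\item The restriction of $\rho$ to $W_F$ embeds in $H^1_\et(\cM_1,\F_p)\otimes k$.
\item The first vectors of such chains with distinct values of $\tau$ are linearly independent over $E$.
\end{enumerate}
\end{thm}
The condition on the digits is automatic if $e\ge2$.
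\begin{proof}
Take an essential embedding $\pi\subset\Pi$ with $\Pi$ injective.
Then $\Pi^{\SL_2(F)}=0$.
Let $y_0$ be a lift of $v_0$.
We apply Proposition~\ref{prop:frobenius} to each step in turn, using that $\iota$ commutes with $\varphi$.
This gives $y_k\in N\setminus uN$ with $\varphi(y_k)=u^{\varepsilon_k}y_{k+1}$ for all $k\ge0$.
Put $t_k=t(\cl(y_k))$.
By Proposition~\ref{prop:class} and \eqref{eq:t},
\[
t_k\le\frac e{p-1}\le\frac e2,\qquad\min(pt_k,e)=\min\Bigl(t_{k+1}+\frac{\varepsilon_k}2,e\Bigr).
\]
Note that $\varepsilon_k\le e$ for all $k$.
If $pt_k\ge e$ for some $k$, then $t_{k+1}\ge e-\varepsilon_k/2\ge e/2$.
This forces $\varepsilon_k=e$ and $pt_{k+1}\ge e$.
By induction all later digits equal $e$, against our assumption.
So $pt_k=t_{k+1}+\varepsilon_k/2$ for all $k$.
As the $t_k$ are bounded,
\[
t_0=\tau/2<1/2 .
\]
In particular $\tau\in\Q$.

For (3), a linear relation among the first vectors makes the same combination of their lifts divisible by $u$.
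Its class then has $t\ge1/2$.
But the terms have distinct values of $t$, all less than $1/2$.
So the relation is trivial.

Let $\xi\in\cS^1(\Pi)\otimes k$ be the leading term of $\cl(y_0)$.
It is fixed by $H$, and $\mu$ and $I'$ act on it by $\sgn$ and $\psi_{\tau/2}^{-1}$.
Embed $\Pi/\pi$ in an injective representation $\Pi'$.
Since $v_0\in\F_q\otimes\pi$, the image of $y_0$ in $N(\Pi')$ is divisible by $u$.
As $t_0<1/2$, the image of $\xi$ in $\cS^1(\Pi')\otimes k$ is zero.
The functor $(\cS^1)^{\sgn}$ is left exact, so $\xi\in\cS^1(\pi)^{\sgn}\otimes k$.

By (S1), $\xi$ generates a finite-dimensional representation of $\Gal_F$.
Let $\rho$ be an irreducible subrepresentation of it.
The normal subgroup $I'$ acts on $\rho$ through Galois conjugates of $\psi_{\tau/2}^{-1}$, and the set of characters of $I_F$ in $\rho$ is stable under conjugation.
So one of them, say $\psi$, agrees with $\psi_{\tau/2}^{-1}$ on $I'$.
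Since $[I_F:I']=2(q-1)$, this proves (1).

For (2), we have $\cS^0(\Pi)=0$.
So $\cS^1(\Pi)^H$ is the $G$-equivariant $H^1$ of $\cM/H$ with coefficients in $\Pi$.
The kernel of its map to $H^1_\et(\cM/H,\Pi)$ is $H^1(G,H^0(\cM/H,\Pi))$, on which $\mu$ acts trivially.
Hence $\rho$ embeds in $H^1_\et(\cM/H,\Pi)\otimes k$.
Linear forms $\Pi\to\F_p$ detect non-trivial $\Pi$-torsors, so one of them maps $\rho$ injectively to $H^1_\et(\cM/H,\F_p)\otimes k$.
Finally $\cM_1\to\cM/H$ has degree prime to $p$.
\end{proof}

\begin{cor}\label{cor:dimension}
In Theorem~\ref{thm:character}, assume that the digits are periodic, and let $m\ge1$ be minimal with $\varepsilon_{k+fm}=\varepsilon_k$ for all $k$.
Then $\dim\rho$ is $m$ or $2m$.
It is $m$ if both $m$ and $\varepsilon_0+\dots+\varepsilon_{fm-1}$ are even.
\end{cor}
\begin{proof}
The number $(q^m-1)\tau$ is an integer with the parity of $\varepsilon_0+\dots+\varepsilon_{fm-1}$.
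Also $2(q-1)$ divides $q^r-1$ for even $r$.
So $\psi^{q^{2m}}=\psi$, and $\psi^{q^m}=\psi$ under the parity assumptions.
It remains to show that $\psi^{q^r}=\psi$ implies $m\mid r$.

We may assume that the digits are not constant.
From $\psi^{q^r}=\psi$ we get $(q^r-1)(q-1)\tau\in\Z[1/p]\cap\Z_{(p)}=\Z$.
Put $\tau_i=\sum_k\varepsilon_{k+fi}p^{-k-1}$, so that $\tau_i\equiv q^i\tau\bmod\Z$.
The digits all lie in $\{0,1\}$ or all lie in $\{1,2\}$.
So the $\tau_i$ lie in an open interval of length $1/(p-1)\le1/2$.
Hence the integer $\tau_{i+r+1}-\tau_{i+r}-\tau_{i+1}+\tau_i$ is zero.
Thus $\tau_{i+r}-\tau_i$ does not depend on $i$, and it is zero by periodicity.
So the digits have period $fr$, and $m\mid r$.
\end{proof}

\subsection{Completion of the proof}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $f\ge2$, take the periodic sequence of types whose period is $2,2$ followed by $fd-4$ types equal to $1$.
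If $f=1$, then $e\ge2$, and we take $*,*$ followed by $d-4$ types equal to $1$.
One period of digits is $0101\,1\cdots1$ or $2121\,1\cdots1$.
Its length is $fd\ge6$, which is the least period, and its sum is even.
It consists of $fd-2$ steps.
Let $\pi$ be the representation over $E$ given by Proposition~\ref{prop:existence}.

Suppose $\pi^{\SL_2(F)}\ne0$.
Then $\pi$ is a character, and $G^1$ acts trivially on it.
Since $0\ne v_0\in V^+$, we get $(q-1)\mid j$, that is, $q=3$.
Then the first step has type $*$, and $\Theta_1=0$ because $P_2$ has no $\SL_2(\F_3)$-invariants.
This contradicts Remark~\ref{rem:zero}.

So Theorem~\ref{thm:character} and Corollary~\ref{cor:dimension} apply, and give $\rho$ of dimension $d$.
We have
\[
\cS^1(\pi)\otimes k=\bigoplus_{E\hookrightarrow k}\cS^1(\pi\otimes_Ek),
\]
so $\rho$ embeds in one of the summands.
The corresponding representation $\pi\otimes_Ek$ is irreducible and admissible.

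The chains starting at the $fd-2$ steps of a period have distinct values of $\tau$.
By Theorem~\ref{thm:character}~(3), $f\dim_E\pi^{I(1)}=\dim_EV^{I(1)}\ge fd-2$, so $\dim_E\pi^{I(1)}\ge4$.
An irreducible admissible representation over $k$ which is not supersingular is a character, a twist of the Steinberg representation or a principal series, and its $I(1)$-invariants have dimension at most two \cite{BL94}.
Hence $\pi\otimes_Ek$ is supersingular.
\end{proof}

We end with the consequence for automorphic forms.
Let $F^+$ be a totally real field with completion $F\ne\Q_p$ at a place $\mathfrak p$, and let $B$ be a totally definite quaternion algebra over $F^+$ which is split at $\mathfrak p$.
Fix a level $U^{\mathfrak p}$ away from $\mathfrak p$.
For a discrete module $M$, let $\mathcal A(M)$ be the representation of $G$ on locally constant functions $B^\times\backslash(B\otimes_{F^+}\mathbb A_{F^+}^\infty)^\times/U^{\mathfrak p}\to M$.

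\begin{cor}\label{cor:automorphic}
Let $\pi$ and a chain with periodic digits be as in Theorem~\ref{thm:character}.
If $\pi\otimes_Ek$ embeds in $\mathcal A(k)$ for some embedding $E\hookrightarrow k$, then the least period of the digits divides $2f$.
In particular, the representations constructed in the proof of Theorem~\ref{thm:main} do not embed in $\mathcal A(k)$.
\end{cor}
\begin{proof}
Since $\mathcal A(k)$ is defined over $\F_p$, all the conjugates of $\pi\otimes_Ek$ embed in it.
By \cite[Theorem 1.3]{Sch18}, $\cS^1(\mathcal A(\Q_p/\Z_p))$ is the direct limit of the groups $H^1(X,\Q_p/\Z_p)$ for a tower of compact Shimura curves $X$.
By the left exactness of $(\cS^1)^{\sgn}$, $\rho$ embeds in $H^1(X,\F_p)\otimes k$ for some $X$.
This space is the reduction of a lattice in $H^1(X,\overline\Q_p)$, whose irreducible Galois constituents have dimension at most two \cite{Car86}.
So $\dim\rho\le2$, and $m\le2$ in Corollary~\ref{cor:dimension}.
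\end{proof}

\begin{thebibliography}{AHHV17}
\bibitem[Abe19]{Abe19}
N.~Abe, \emph{Modulo $p$ parabolic induction of pro-$p$-Iwahori Hecke algebra}, J. Reine Angew. Math. \textbf{749} (2019).

\bibitem[AHHV17]{AHHV17}
N.~Abe, G.~Henniart, F.~Herzig, and M.-F. Vign\'eras, \emph{A classification of irreducible admissible mod $p$ representations of $p$-adic reductive groups}, J. Amer. Math. Soc. \textbf{30} (2017).

\bibitem[BL94]{BL94}
L.~Barthel and R.~Livn\'e, \emph{Irreducible modular representations of $\GL_2$ of a local field}, Duke Math. J. \textbf{75} (1994).

\bibitem[BP12]{BP12}
C.~Breuil and V.~Pa\v{s}k\=unas, \emph{Towards a modulo $p$ Langlands correspondence for $\GL_2$}, Mem. Amer. Math. Soc. \textbf{216} (2012).

\bibitem[Bre03]{Bre03}
C.~Breuil, \emph{Sur quelques repr\'esentations modulaires et $p$-adiques de $\GL_2(\Q_p)$. I}, Compositio Math. \textbf{138} (2003).

\bibitem[Bre11]{Bre11}
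C.~Breuil, \emph{Diagrammes de Diamond et $(\varphi,\Gamma)$-modules}, Israel J. Math. \textbf{182} (2011).

\bibitem[Car86]{Car86}
H.~Carayol, \emph{Sur les repr\'esentations $l$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{19} (1986).

\bibitem[CDN20]{CDN20}
P.~Colmez, G.~Dospinescu, and W.~Nizio\l, \emph{Cohomologie $p$-adique de la tour de Drinfeld: le cas de la dimension $1$}, J. Amer. Math. Soc. \textbf{33} (2020), arXiv:1704.08928.

\bibitem[CDN23]{CDN23}
P.~Colmez, G.~Dospinescu, and W.~Nizio\l, \emph{Factorisation de la cohomologie \'etale $p$-adique de la tour de Drinfeld}, Forum Math. Pi \textbf{11} (2023), arXiv:2204.11214.

\bibitem[\v{C}K19]{CK19}
K.~\v{C}esnavi\v{c}ius and T.~Koshikawa, \emph{The $A_{\inf}$-cohomology in the semistable case}, Compos. Math. \textbf{155} (2019).

\bibitem[FGL08]{FGL08}
L.~Fargues, A.~Genestier, and V.~Lafforgue, \emph{L'isomorphisme entre les tours de Lubin--Tate et de Drinfeld}, Progr. Math. \textbf{262}, Birkh\"auser, 2008.

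\bibitem[GK20]{GK20}
E.~Gro{\ss}e-Kl\"onne, \emph{Supersingular Hecke modules as Galois representations}, Algebra Number Theory \textbf{14} (2020).

\bibitem[HW24]{HW24}
Y.~Hu and H.~Wang, \emph{On some mod $p$ representations of quaternion algebra over $\Q_p$}, Compos. Math. \textbf{160} (2024).

\bibitem[Oll10]{Oll10}
R.~Ollivier, \emph{Parabolic induction and Hecke modules in characteristic $p$ for $p$-adic $\GL_n$}, Algebra Number Theory \textbf{4} (2010).

\bibitem[Pan17]{Pan17}
L.~Pan, \emph{First covering of the Drinfel'd upper half-plane and Banach representations of $\GL_2(\Q_p)$}, Algebra Number Theory \textbf{11} (2017).

\bibitem[Pa\v{s}04]{Pas04}
V.~Pa\v{s}k\=unas, \emph{Coefficient systems and supersingular representations of $\GL_2(F)$}, M\'em. Soc. Math. Fr. \textbf{99} (2004).

\bibitem[Pa\v{s}22]{Pas22}
V.~Pa\v{s}k\=unas, \emph{On some consequences of a theorem of J.~Ludwig}, J. Inst. Math. Jussieu \textbf{21} (2022).

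\bibitem[Ray74]{Ray74}
M.~Raynaud, \emph{Sch\'emas en groupes de type $(p,\dots,p)$}, Bull. Soc. Math. France \textbf{102} (1974).

\bibitem[Sch14]{Sch14}
M.~Schein, \emph{On the universal supersingular mod $p$ representations of $\GL_2(F)$}, J. Number Theory \textbf{141} (2014).

\bibitem[Sch23]{Sch23}
M.~Schein, \emph{A family of irreducible supersingular representations of $\GL_2(F)$ for some ramified $p$-adic fields}, Israel J. Math. \textbf{255} (2023).

\bibitem[Sch18]{Sch18}
P.~Scholze, \emph{On the $p$-adic cohomology of the Lubin--Tate tower}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{51} (2018), arXiv:1506.04022.

\bibitem[SW13]{SW13}
P.~Scholze and J.~Weinstein, \emph{Moduli of $p$-divisible groups}, Camb. J. Math. \textbf{1} (2013).

\bibitem[She22]{She22}
M.~Sheth, \emph{On irreducible supersingular representations of $\GL_2(F)$}, Pacific J. Math. \textbf{321} (2022).

\bibitem[Str08]{Str08}
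M.~Strauch, \emph{Geometrically connected components of Lubin--Tate deformation spaces with level structures}, Pure Appl. Math. Q. \textbf{4} (2008).

\bibitem[Tei90]{Tei90}
J.~Teitelbaum, \emph{Geometry of an \'etale covering of the $p$-adic upper half plane}, Ann. Inst. Fourier \textbf{40} (1990).

\bibitem[Vig05]{Vig05}
M.-F. Vign\'eras, \emph{Pro-$p$-Iwahori Hecke ring and supersingular $\overline{\mathbf F}_p$-representations}, Math. Ann. \textbf{331} (2005).
\end{thebibliography}
\end{document}
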